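\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prp}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Almost everywhere summability on M\'etivier groups]{The critical index for almost everywhere\\ Bochner--Riesz summability on M\'etivier groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a homogeneous sublaplacian on a M\'etivier group $G$ of topological dimension $d$ and homogeneous dimension $Q$. For $\alpha>0$ and $2\le p\le\infty$, we prove that the Bochner--Riesz means $(1-L/R)_+^\alpha f$ converge almost everywhere for all $f\in L^p(G)$ if and only if
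\[\alpha>\max\left\{\frac{Q-1}{4}-\frac{Q}{2p},\ \frac{d-1}{2}-\frac{Q}{p}\right\}.\]
The result covers all Heisenberg and H-type groups, and is new already for the three-dimensional Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

Let $L$ be a nonnegative self-adjoint operator on the $L^2$ space of a measure space. By the spectral theorem, its \emph{Bochner--Riesz means}
\[S_R^\alpha=(1-L/R)_+^\alpha\]
of order $\alpha>0$ tend strongly to the identity as $R\to\infty$. Whether $S_R^\alpha f\to f$ almost everywhere for every $f\in L^p$ depends on the geometry behind $L$. For the Laplacian on $\R^d$ and $p\ge2$, Carbery, Rubio de Francia and Vega \cite{CRV} proved convergence in the optimal range $\alpha>d(1/2-1/p)-1/2$. The critical index is also known for the Hermite operator \cite{CDHLY} and the twisted Laplacian \cite{JLR}, where it is half the Euclidean one.

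For a homogeneous sublaplacian on a stratified group $G$, two dimensions compete for the role of $d$: the topological dimension, still denoted by $d$, and the homogeneous dimension $Q$. Let $p\ge2$. The maximal estimates of Mauceri and Meda \cite{MaMe} give convergence for $\alpha>(Q-1)(1/2-1/p)$. On the Heisenberg groups, Gorges and M\"uller \cite{GM} adapted the weighted $L^2$ method of \cite{CRV} and obtained convergence for $\alpha>0$ such that
\begin{equation}\label{eq:GM}
\alpha>(d-1)\left(\frac12-\frac{Q}{(Q-1)p}\right).
\end{equation}
Horwich and Martini \cite{HM} treated the H-type groups, in a somewhat smaller range of the same shape. More recent work on Heisenberg and M\'etivier groups \cite{Niedorf,Singh,MNSS} is concerned with $L^p\to L^p$ estimates for multipliers and square functions; such estimates cannot give the optimal range for large finite $p$ (see \S\ref{subsection:global}). As far as we know, that range has not been determined for any non-abelian stratified group.

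We determine it, endpoints included, for every M\'etivier group and every homogeneous sublaplacian on it. Set
\begin{equation}\label{eq:index}
\alpha(p)=\max\left\{0,\ \frac{Q-1}{4}-\frac{Q}{2p},\ \frac{d-1}{2}-\frac Qp\right\}.
\end{equation}
For $2\le p\le\infty$ we prove that:
\begin{itemize}
\item if $\alpha>\alpha(p)$, then $S_R^\alpha f\to f$ almost everywhere for all $f\in L^p(G)$ (Theorem~\ref{thm:convergence});
\item if $0<\alpha\le\alpha(p)$, then there is $f\in L^p(G)$ such that $\limsup_{R\to\infty}|S_R^\alpha f|=\infty$ almost everywhere (Theorem~\ref{thm:divergence}).
\end{itemize}
In particular, the means of every positive order converge on $L^p(G)$ precisely when $p\le 2Q/(Q-1)$, while \eqref{eq:GM} is not optimal for any finite $p$ beyond this value. The cases $\alpha=0$ and $p<2$, which are not fully understood even in the Euclidean plane, are not considered.

The last term in \eqref{eq:index} is an obstruction of the familiar kind: for orders up to this value, the convolution kernel of $S_R^\alpha$ is not in $L^{p'}(G)$. The middle term has a different origin. A wave of frequency $1$ which fills a ball of radius $t$ can be focused at the identity, but its central frequencies are $O(1/t)$, so the focus is blurred to width $t$ in the central variables. After a dilation, this blurring makes it profitable to observe the wave on a whole ball of radius $\sqrt t$.

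The proof of convergence rests on the method by which Martini \cite[\S3]{Martini}, extending Hebisch and Zienkiewicz \cite{HZ}, lowers the regularity threshold in multiplier theorems. One adjoins the central derivatives to $L$, and expresses the first-layer coordinates through central derivatives and differences of left- and right-invariant vector fields. In \S\ref{section:weighted} we show that the algebra of operators so obtained is stable under commutation with the second-layer coordinates. This localizes the kernels in both layers, without any use of Laguerre expansions. (Decompositions in the central frequency, combined with second-layer weights, were used on other classes of groups in \cite{MM14}.) In \S\ref{section:local}, the trace lemmas of \cite{CRV,GM,HM} are replaced by a commutator argument of Kato--Putnam type \cite{Kato}, applied to each range of central frequencies separately. The two ingredients are combined in \S\ref{section:convergence}.

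The counterexamples of \S\ref{section:divergence} start from Mehler's formula and stationary phase, as in \cite{MM16}. To reach the endpoint we use Besicovitch sets, following Fefferman \cite{Fefferman}, and we pass to almost everywhere divergence by random translations, as in \cite{Stein}. In \S\ref{section:examples} we also improve the result of \cite{MaMe} on convergence for arbitrary stratified groups.

\subsection*{Notation and preliminary remarks}
We write $G=\R^n\times\R^m$, with $m\ge1$ and product
\[(z,u)(z',u')=(z+z',u+u'+\tfrac12[z,z']),\]
so that $d=n+m$ and $Q=n+2m$. For $\mu\in\R^m$, the skew-symmetric matrix $J_\mu$ is defined by $J_\mu z\cdot z'=\mu\cdot[z,z']$. Except in \S\ref{subsection:stratified}, $G$ is a \emph{M\'etivier group}: $J_\mu$ is invertible for $\mu\ne0$. In particular $n\ge2$. The vector fields
\[X_j=\partial_{z_j}+\tfrac12[z,e_j]\cdot\nabla_u,\qquad Y_j=\partial_{z_j}-\tfrac12[z,e_j]\cdot\nabla_u\]
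are left- and right-invariant respectively. We set $L=-\sum_jX_j^2$; every homogeneous sublaplacian has this form in suitable coordinates. We also set $U=-i\nabla_u$. Functions of $U$ are convolutions in the variable $u$, and commute with the $X_j$, the $Y_j$ and the functions of $L$. If $\gamma\in C_c^\infty(\R^m)$, then $\gamma(MU)$ is bounded on every $L^p(G)$, uniformly in $M>0$.

The dilations are $\delta_r(z,u)=(rz,r^2u)$. The Carnot--Carath\'eodory distance of $x=(z,u)$ from the identity is denoted by $|x|_G$; it is subadditive and comparable to $|z|+|u|^{1/2}$. We put $B_r=\{|x|_G\le r\}$ and
\[f*g(x)=\int_Gf(xy^{-1})g(y)\,dy=\int_Gf(y^{-1})g(yx)\,dy.\]
The kernel $\breve F$ of $F(L)$ is defined by $F(L)f=f*\breve F$; the kernel of $F(L/R)$ is then $R^{Q/2}\breve F\circ\delta_{\sqrt R}$.

We recall some facts which hold on every stratified group. By \cite{Folland},
\begin{equation}\label{eq:folland}
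\|X_{j_1}\cdots X_{j_k}f\|_2\lesssim\|L^{k/2}f\|_2,\qquad \|f\|_\infty\lesssim\|(1+L)^Qf\|_2.
\end{equation}
In our setting the first inequality shows that the joint spectrum of $(L,U)$ lies in a cone $\{(\lambda,\mu):|\mu|\le C\lambda\}$. By \cite[Theorem 2.7]{Martini}, if $F$ is smooth and supported in a fixed compact set, then
\begin{equation}\label{eq:martini}
\|(1+|\cdot|_G)^ND\breve F\|_2\lesssim_{N,D}\|F\|_{C^{N+1}}
\end{equation}
for all $N\in\N$ and all left-invariant differential operators $D$. In particular $\breve F$ belongs to the Schwartz class $\Sz(G)$.

The order $\alpha>0$ is fixed throughout, and $k_R$ denotes the kernel of $S_R^\alpha$. If $k_1\in L^{p'}(G)$, then $S_R^\alpha f=f*k_R$ is defined everywhere for all $f\in L^p(G)$. Our counterexamples will be functions $f\in L^p(G)$ with the property that
\begin{equation}\label{eq:tame}
\psi(L)f\in\Sz(G)\qquad\text{for all }\psi\in C_c^\infty(\R).
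\end{equation}
For them, $S_R^\alpha f=S_R^\alpha(\psi(L)f)$, with $\psi=1$ on $[0,R]$, is defined without any condition on $k_1$. The two definitions agree when both apply.

Finally, for $2\le p\le\infty$ we write $a=1/2-1/p$, so that
\begin{equation}\label{eq:indexa}
\alpha(p)=\max\left\{0,\ \frac{Qa}2-\frac14,\ Qa-\frac{m+1}2\right\}.
\end{equation}

\section{Weighted estimates}\label{section:weighted}

Choose $\eta\in C_c^\infty(\left]1/2,2\right[)$ such that $\sum_{j\in\Z}\eta(2^j\lambda)=1$ for $\lambda>0$. Until the end of \S\ref{section:convergence}, $t$ is one of the numbers $4,8,16,\dots$, and
\[F_t(\lambda)=(t(1-\lambda))_+^\alpha\,\eta(t(1-\lambda)).\]
Then, for some $F_0\in C_c^\infty(\R)$,
\begin{equation}\label{eq:dyadic}
(1-\lambda)_+^\alpha=F_0(\lambda)+\sum_tt^{-\alpha}F_t(\lambda)\qquad\text{for }\lambda\ge0.
\end{equation}
For $1\le r\le4$, the function $F_t(\cdot/r)$ is supported in $I_r=[r-2r/t,r]\subseteq[1/2,4]$, and its $j$-th derivative is $O(t^j)$. By \eqref{eq:martini}, the kernel $K_r$ of $F_t(L/r)$ satisfies
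\begin{equation}\label{eq:rough}
\|(1+|\cdot|_G/t)^NK_r\|_2\lesssim_Nt.
\end{equation}
Thus $K_r$ is essentially supported in $B_t$. We are going to show that, once the central frequency is localized, a much smaller set suffices.

Fix a real $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,4]$. Fix also a real $\beta\in C_c^\infty(\R^m)$ equal to $1$ on a ball about the origin, so large that $\beta(U)\psi(L)=\psi(L)$. For $M\in\{1,2,4,\dots,t\}$, set
\[\chi_M(\mu)=\beta(M\mu)-\beta(2M\mu)\quad\text{if }M<t,\qquad\chi_t(\mu)=\beta(t\mu),\]
and $K_{r,M}=\chi_M(U)K_r$. Then $K_r=\sum_MK_{r,M}$. No implicit constant below depends on $t$, $r$ or $M$.

Suppose that $M<t$, so that $M\supp\chi_M$ is a fixed compact subset of $\R^m\setminus\{0\}$. Let $\Sz_M$ be the space of the Schwartz functions whose partial Fourier transform in $u$ vanishes for $\mu\notin\supp\chi_M$. It is stable under multiplication by polynomials. We call an operator on $\Sz_M$ \emph{admissible} if it is a noncommutative polynomial in the $X_j$, the $Y_j$ and operators $\gamma(MU)$ with $\gamma\in C^\infty(\R^m\setminus\{0\})$, where the polynomial and the functions $\gamma$ do not depend on $M$.

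\begin{lem}\label{lem:algebra}
Multiplication by $z_j/M$ is admissible. If $D$ is admissible, then so is the commutator $[D,u_l/M]$.
\end{lem}
\begin{proof}
After a partial Fourier transform in $u$, the vector $X-Y$ of operators becomes multiplication by $iJ_\mu z$. By the M\'etivier condition,
\[z/M=-iJ_{MU}^{-1}(X-Y)\qquad\text{on }\Sz_M,\]
which proves the first assertion. The second need only be checked on generators, and for them
\[[X_j,u_l/M]=-[Y_j,u_l/M]=\tfrac12[z/M,e_j]_l,\qquad[\gamma(MU),u_l/M]=-i(\partial_l\gamma)(MU).\qedhere\]
\end{proof}

\begin{lem}\label{lem:schroedinger}
Let $M<t$, and let $g_s\in\Sz_M$ be the kernel of $e^{isL}\psi(L)\chi_M(U)$. For every admissible $D$ and every $\sigma\in\N^m$,
\[\|D(u/M)^\sigma g_s\|_2\lesssim_{D,\sigma}(1+|s|)^{|\sigma|}\qquad\text{for all }s\in\R.\]
\end{lem}
\begin{proof}
The $X_j$ commute with the $Y_k$, and both commute with functions of $U$. By \eqref{eq:folland}, it is therefore enough, for each $\sigma$, to consider operators
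\[D=(1+L)^NY_{j_1}\cdots Y_{j_k}\gamma(MU).\]
These commute with $L$. Set $w_s=D(u/M)^\sigma g_s$.

The function $(u/M)^\sigma g_0$ is a sum of terms $\gamma'(MU)(u/M)^{\sigma'}\breve\psi$, with $\gamma'\in C_c^\infty(\R^m\setminus\{0\})$ independent of $M$. Since $\breve\psi\in\Sz(G)$ and $M\ge1$, we have $\|w_0\|_2\lesssim1$. Moreover
\[\partial_sw_s-iLw_s=iD\,[(u/M)^\sigma,L]\,g_s.\]
The right-hand side vanishes if $\sigma=0$. Otherwise, by Lemma~\ref{lem:algebra}, it is a sum of terms $D'(u/M)^{\sigma'}g_s$ with $D'$ admissible and $|\sigma'|<|\sigma|$. Since $e^{isL}$ is unitary, Duhamel's formula and induction on $|\sigma|$ give the result.
\end{proof}

\begin{prp}\label{prp:localization}
For all $M\le t$ and $N\in\N$,
\begin{equation}\label{eq:twolayers}
\left\|\left(1+\frac{|z|}M+\frac{|u|}{Mt}\right)^NK_{r,M}\right\|_2\lesssim_Nt.
\end{equation}
Consequently, if $\varepsilon>0$ and $E_M=\{|z|\le t^\varepsilon M,\ |u|\le t^{1+\varepsilon}M\}$, then
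\begin{equation}\label{eq:tails}
\|K_{r,M}\|_{L^q(G\setminus E_M)}\lesssim_{\varepsilon,N}t^{-N}\qquad\text{for }1\le q\le2.
\end{equation}
\end{prp}
\begin{proof}
If $M=t$, the weight in \eqref{eq:twolayers} is $O((1+|x|_G/t)^{2N})$. The operator $\beta(tU)$ is convolution in $u$ with an $L^1$-normalized Schwartz function of width $t$, so it is uniformly bounded for the weighted norm in \eqref{eq:twolayers}. Hence the estimate follows from \eqref{eq:rough}.

If $M<t$, Fourier inversion for $F_t(\cdot/r)$ gives $K_{r,M}=\int_\R c(s)g_s\,ds$, where $|c(s)|\lesssim_{N'}t^{-1}(1+|s|/t)^{-N'}$ for every $N'$. By the two lemmas,
\[\|(z/M)^\tau(u/M)^\sigma K_{r,M}\|_2\lesssim t^{|\sigma|}\]
for all multi-indices $\tau,\sigma$, and \eqref{eq:twolayers} follows.

Finally, \eqref{eq:tails} comes from \eqref{eq:twolayers}, with a larger $N$, by H\"older's inequality.
\end{proof}

\section{Local estimates}\label{section:local}

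We next estimate how much of a function with thin spectrum can lie in a given ball. Let
\begin{equation}\label{eq:generator}
A=\sum_jz_jX_j+2\sum_lu_l\partial_{u_l}+\frac Q2.
\end{equation}
Since $[z,z]=0$, the first sum equals $z\cdot\nabla_z$. Hence $A$ is the derivative at $s=1$ of the unitary dilations $V_sg=s^{Q/2}g\circ\delta_s$.

\begin{lem}\label{lem:kato}
For every interval $I\subseteq[1/2,4]$ of positive length and every $g\in\Sz(G)$,
\[\|\one_I(L)g\|_2^2\le4|I|\,\|g\|_2\|Ag\|_2.\]
\end{lem}
\begin{proof}
Take a smooth $\Theta$ such that $0\le\Theta\le2|I|$, $\Theta'\ge\one_I$, and $\Theta'$ has compact support. By homogeneity, $\langle\Theta(L)V_sg,V_sg\rangle=\langle\Theta(s^2L)g,g\rangle$. Differentiation at $s=1$ gives
\[\Re\langle\Theta(L)g,Ag\rangle=\langle L\Theta'(L)g,g\rangle\ge\tfrac12\|\one_I(L)g\|_2^2.\qedhere\]
\end{proof}

For $1\le\rho\le t$, define $\kappa(\rho,M)>0$ by
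\[\kappa(\rho,M)^2=\min\left\{1,\frac{\rho+\rho^2/M}t\right\}\,\min\left\{1,\frac{\rho^2}M\right\}^m.\]

\begin{prp}\label{prp:trace}
For $1\le\rho\le t$,
\begin{equation}\label{eq:trace}
\|\one_{B_\rho}\,\chi_M(U)\,\one_{I_r}(L)\|_{2\to2}\lesssim\kappa(\rho,M).
\end{equation}
Moreover $\|K_{r,M}\|_2\lesssim\kappa(1,M)$.
\end{prp}
\begin{proof}
We estimate the adjoint. Let $h$ be supported in $B_\rho$, with $\|h\|_2=1$, and set $h_1=h*\breve\psi$ and $g=\chi_M(U)h_1$. Then $g\in\Sz(G)$ and $\one_{I_r}(L)\chi_M(U)h=\one_{I_r}(L)g$.

By Young's inequality, $\|(1+|\cdot|_G/\rho)^NDh_1\|_2\lesssim_{N,D}1$ for every left-invariant $D$. In terms of the norm $\|w\|_*=\|(1+|u|/\rho^2)^mw\|_2$, this gives
\begin{equation}\label{eq:star}
\|h_1\|_*\lesssim1,\qquad\|z_jX_jh_1\|_*\lesssim\rho,\qquad\|u_lh_1\|_*\lesssim\rho^2.
\end{equation}
Put $b=\min\{1,\rho^2/M\}^{m/2}$. For fixed $\gamma\in C_c^\infty(\R^m)$ we have
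\begin{equation}\label{eq:bernstein}
\|\gamma(MU)w\|_2\lesssim b\,\|w\|_*.
\end{equation}
This is trivial if $b=1$. Otherwise, apply Young's inequality in $u$: the kernel of $\gamma(MU)$ has norm $O(M^{-m/2})$ in $L^2(\R^m)$, and $\|w\|_{L^2_zL^1_u}\lesssim\rho^m\|w\|_*$ by the Cauchy--Schwarz inequality.

Now $z_jX_j$ commutes with $\chi_M(U)$, while
\[u_l\partial_{u_l}\chi_M(U)h_1=M^{-1}\gamma_1(MU)(u_lh_1)+\gamma_2(MU)h_1,\]
where $\gamma_1,\gamma_2$ belong to a fixed finite subset of $C_c^\infty(\R^m)$. From \eqref{eq:generator}, \eqref{eq:star} and \eqref{eq:bernstein} we obtain
\[\|g\|_2\lesssim b,\qquad\|Ag\|_2\lesssim(\rho+\rho^2/M)\,b.\]
Since $|I_r|\le8/t$, Lemma~\ref{lem:kato} and the trivial bound by $\|g\|_2$ yield $\|\one_{I_r}(L)g\|_2\lesssim\kappa(\rho,M)$, which is \eqref{eq:trace}.

For $\rho=1$, the inequalities \eqref{eq:star} also hold with $h_1=\breve\psi$. In this case $K_{r,M}=F_t(L/r)g$, and the last assertion follows.
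\end{proof}

\begin{cor}\label{cor:maximal}
For $h\in L^2(G)$ and $1\le\rho\le t$,
\begin{gather}
\label{eq:localmax}\Big\|\sup_{1\le r\le4}|h*K_{r,M}|\Big\|_{L^2(B_\rho)}\lesssim\kappa(\rho,M)\|h\|_2,\\
\label{eq:globalmax}\Big\|\sup_{R>0}|F_t(L/R)h|\Big\|_2\lesssim\|h\|_2.
\end{gather}
\end{cor}
\begin{proof}
Apply the elementary inequality
\[\sup_{[1,4]}|\phi|^2\lesssim t\int_1^4\big(|\phi(r)|^2+|t^{-1}\phi'(r)|^2\big)\,dr\]
to $\phi(r)=h*K_{r,M}(x)$, and integrate over $B_\rho$. Both $F_t(\lambda/r)$ and $t^{-1}\partial_r[F_t(\lambda/r)]$ are $O(\one_{I_r}(\lambda))$. By \eqref{eq:trace}, the square of the left-hand side of \eqref{eq:localmax} is thus at most a constant times
\[\kappa(\rho,M)^2\;t\int_1^4\|\one_{I_r}(L)h\|_2^2\,dr.\]
Each $\lambda$ belongs to $I_r$ for a set of $r$ of measure $O(1/t)$, and \eqref{eq:localmax} follows from the spectral theorem. The same argument in the variable $\log R\in\R$, without using \eqref{eq:trace}, proves the well-known estimate \eqref{eq:globalmax}.
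\end{proof}

\section{Convergence}\label{section:convergence}

The estimates of the last two sections are linked by H\"older's inequality.

\begin{prp}\label{prp:singlescale}
Let $2\le p\le\infty$ and $\varepsilon>0$. For $1\le\rho\le t$ and $f\in L^p(G)$,
\[\Big\|\sup_{1\le r\le4}|F_t(L/r)f|\Big\|_{L^2(B_\rho)}\lesssim_\varepsilon t^{\alpha(p)+\varepsilon}\rho^{Qa}\|f\|_p.\]
Moreover $\|\breve F_t\|_{p'}\lesssim_\varepsilon t^{\alpha(p)+\varepsilon}$.
\end{prp}
\begin{proof}
There are $O(\log t)$ values of $M$, so we may treat each $K_{r,M}$ separately. We may also allow a loss $t^{C\varepsilon}$. Let $h$ be the restriction of $f$ to the set $B_\rho E_M^{-1}$. By \eqref{eq:tails}, $(f-h)*K_{r,M}=O(t^{-N}\|f\|_p)$ on $B_\rho$ for every $N$, uniformly in $r$, so this term is negligible. Since $\rho\le t$, the group law gives
\[|B_\rho E_M^{-1}|\lesssim t^{d\varepsilon}\max\{\rho,M\}^n\max\{\rho^2,Mt\}^m,\]
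and $\|h\|_2\le|B_\rho E_M^{-1}|^a\|f\|_p$. In view of \eqref{eq:localmax}, it remains to show that
\begin{equation}\label{eq:Xi}
\Xi(\rho,M):=\rho^{-Qa}\,\kappa(\rho,M)\left(\max\{\rho,M\}^n\max\{\rho^2,Mt\}^m\right)^a\lesssim t^{\alpha(p)}.
\end{equation}
Observe that $ma-1/2\le Qa/2-1/4\le\alpha(p)$.

Suppose first that $M\le\rho$. If $\rho^2\ge Mt$, then $\Xi\le1$. Otherwise $1\le Mt/\rho^2\le t$ and $\Xi\sim(Mt/\rho^2)^{ma-1/2}$, so \eqref{eq:Xi} holds.

Suppose now that $\rho\le M$. Then
\[\Xi\sim\rho^{-Qa}(\rho/t)^{1/2}\min\{1,\rho^2/M\}^{m/2}(M^dt^m)^a.\]
In the coordinates $(\log\rho,\log M)$, the line $M=\rho^2$ divides the region $1\le\rho\le M\le t$ into two triangles. On each of them the logarithm of the last expression is affine. The maximum is therefore attained at one of the vertices
\[(\rho,M)=(1,1),\quad(1,t),\quad(\sqrt t,t),\quad(t,t),\]
where the values are, respectively,
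\[t^{ma-1/2},\qquad t^{Qa-(m+1)/2},\qquad t^{Qa/2-1/4},\qquad1.\]
By \eqref{eq:indexa}, this proves \eqref{eq:Xi}.

Finally, by \eqref{eq:tails} and Proposition~\ref{prp:trace},
\[\|K_{1,M}\|_{p'}\lesssim|E_M|^a\kappa(1,M)+1\lesssim t^{d\varepsilon}\,\Xi(1,M)+1,\]
which gives the estimate for $\breve F_t=\sum_MK_{1,M}$.
\end{proof}

\begin{theo}\label{thm:convergence}
Let $G$ be a M\'etivier group, $2\le p\le\infty$ and $\alpha>\alpha(p)$. Then $k_1\in L^{p'}(G)$. For all $f\in L^p(G)$,
\begin{equation}\label{eq:mainmax}
\Big\|\sup_{R\ge1}|S_R^\alpha f|\Big\|_{L^2(B_1)}\lesssim\|f\|_p,
\end{equation}
and $S_R^\alpha f\to f$ almost everywhere as $R\to\infty$.
\end{theo}
\begin{proof}
By Proposition~\ref{prp:singlescale}, the series of kernels corresponding to \eqref{eq:dyadic} converges in $L^{p'}(G)$. The contribution of $F_0$ to \eqref{eq:mainmax} is dominated by the Hardy--Littlewood maximal function. So \eqref{eq:mainmax} follows once we show that, for every $\varepsilon>0$,
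\[\Big\|\sup_{R\ge1}|F_t(L/R)f|\Big\|_{L^2(B_1)}\lesssim_\varepsilon t^{\alpha(p)+C\varepsilon}\|f\|_p.\]

The range $1\le R\le t^2$ is covered by $O(\log t)$ intervals $[\rho^2,4\rho^2]$ with $1\le\rho\le t$. We have
\[F_t(L/(\rho^2r))f=\big(F_t(L/r)(f\circ\delta_{1/\rho})\big)\circ\delta_\rho\]
and $\rho^{-Q/2}\rho^{Qa}\rho^{Q/p}=1$. Hence Proposition~\ref{prp:singlescale} gives the required bound on each interval.

For the range $R\ge t^2$, let $h$ be the restriction of $f$ to $B_{2t^\varepsilon}$. Its contribution is $O(t^{Q\varepsilon}\|f\|_p)$, by \eqref{eq:globalmax} and H\"older's inequality. On $B_1$, by \eqref{eq:rough},
\begin{align*}
|F_t(L/R)(f-h)|&\le R^{Q/(2p)}\,\|\breve F_t\|_{L^{p'}(G\setminus B_{t^\varepsilon\sqrt R})}\,\|f\|_p\\
&\lesssim_N R^{Q/2}\,t^{Q+1}\,\big(t^\varepsilon\sqrt R/t\big)^{-N}\|f\|_p.
\end{align*}
For large $N$ this is $O(\|f\|_p)$, uniformly in $R\ge t^2$. Thus \eqref{eq:mainmax} is proved.

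If $f\in\Sz(G)$, then $S_R^\alpha f\to f$ uniformly, by \eqref{eq:folland} and the spectral theorem. For $p<\infty$, density and \eqref{eq:mainmax} then give convergence almost everywhere on $B_1$ for all $f\in L^p(G)$. For $p=\infty$, the case $p=2$ applies to $f\one_{B_2}$, while the means of the remainder are bounded on $B_1$ by $\|f\|_\infty\|k_1\|_{L^1(G\setminus B_{\sqrt R})}$, which tends to $0$. By left-invariance, $B_1$ can be replaced by any of its left translates.
\end{proof}

\section{Divergence}\label{section:divergence}

In this section $t$ is a large real number. Fix $\zeta\in C_c^\infty(\left]1/2,2\right[)$ equal to $1$ near $1$, and $\tilde\zeta\in C_c^\infty(\left]1/4,4\right[)$ equal to $1$ on $[1/2,2]$. For functions $b\in C_c^\infty(\R)$ and $\beta_0\in C_c^\infty(\R^m)$ to be chosen, set
\[P_t(\lambda)=\zeta(\lambda)\int_\R b(\sigma)e^{it\sigma(1-\lambda)}\,d\sigma,\qquad T_t=P_t(L)\beta_0(tU),\]
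and let $\Kern_t$ be the kernel of $T_t$. We first show that, at distance about $t$ from the identity, $\Kern_t$ looks like a plane wave on balls of radius about $\sqrt t$.

\begin{lem}\label{lem:planewave}
For a suitable choice of $b$ and $\beta_0$, there exist a nonempty bounded open set $\Omega\subseteq G$, smooth maps $\phi:\Omega\to\R$ and $\omega:\Omega\to S^{n-1}$, and $\varepsilon_0>0$ such that
\begin{equation}\label{eq:planewave}
\left|t^{Q-(d-1)/2}\,e^{-i(t\phi(y)+\omega(y)\cdot z)}\,\Kern_t(\delta_t(y)\,x)-1\right|\le\frac14
\end{equation}
for all large $t$, all $y\in\Omega$ and all $x=(z,u)\in B_{\varepsilon_0\sqrt t}$. Moreover there is an open cap $C_0\subseteq S^{n-1}$ such that $|\omega^{-1}(C)|\gtrsim|C|$ for all Borel sets $C\subseteq C_0$, where $|C|$ denotes surface measure.
\end{lem}
\begin{proof}
Omitting the factor $\zeta$ changes $P_t(\lambda)$ by $O(t^{-N}(1+\lambda)^{-N})$ for every $N$. By \eqref{eq:folland} and duality, it changes $\Kern_t$ by $O(t^{-N})$ in $L^\infty(G)$. We therefore omit it.

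Let $|J_\mu|=(-J_\mu^2)^{1/2}$. By Mehler's formula \cite{Cygan}, the partial Fourier transform in $u$ of the kernel of $e^{-sL}$ is
\[(4\pi s)^{-n/2}\det\left(\frac{s|J_\mu|}{\sinh(s|J_\mu|)}\right)^{1/2}\exp\left(-\tfrac14|J_\mu|\coth(s|J_\mu|)z\cdot z\right).\]
This extends analytically to $\Re s>0$, and continuously to imaginary $s\ne0$ as long as $\|sJ_\mu\|<\pi$. Take $b$ supported near $1$ and $\beta_0$ supported near $0$, with $b(1)\beta_0(0)\ne0$. The substitutions $s=it\sigma$ and $\mu=\nu/t$ give, for $y=(w,v)$,
\[\Kern_t(\delta_ty)=t^{-m-n/2}\iint e^{it\Phi(\sigma,\nu;y)}\,\tilde b(\sigma,\nu)\,d\sigma\,d\nu.\]
Here $\tilde b$ is $b(\sigma)\beta_0(\nu)$ times a nonvanishing smooth function independent of $t$, and
\begin{align*}
\Phi(\sigma,\nu;y)&=\sigma+\tfrac14|J_\nu|\cot(\sigma|J_\nu|)w\cdot w+\nu\cdot v\\
&=\sigma+\frac{|w|^2}{4\sigma}-\frac\sigma{12}|J_\nu w|^2+\nu\cdot v+O(|\nu|^4).
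\end{align*}
The phase is smooth, since it involves only even functions of $|J_\nu|$.

Fix $y_0=(w_0,0)$ with $|w_0|=2$. Then $(\sigma,\nu)=(1,0)$ is a critical point of $\Phi(\cdot\,;y_0)$. It is nondegenerate, because $\nu\mapsto|J_\nu w_0|^2$ is positive definite by the M\'etivier condition. If the supports of $b$ and $\beta_0$ are small enough, stationary phase in $m+1$ variables \cite[Theorem 7.7.6]{Hormander} gives
\begin{equation}\label{eq:asymptotics}
\Kern_t(\delta_ty)=t^{(d-1)/2-Q}\,e^{it\phi(y)}\,\big(c(y)+O(1/t)\big)
\end{equation}
uniformly for $y$ near $y_0$. Here $\phi(y)$ is the value of $\Phi$ at its critical point $(\sigma(y),\nu(y))$, and $c$ is smooth with $c(y_0)\ne0$. We multiply $b$ by a constant so that $c(y_0)=1$.

Set $\omega=(X_1\phi,\dots,X_n\phi)$. At the critical point $\nabla_v\phi=\nu$ and $\nabla_w\phi=\nabla_w\Phi$, so
\[\omega=\tfrac12|J_\nu|\cot(\sigma|J_\nu|)w+\tfrac12J_\nu w.\]
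The two summands are orthogonal, since $J_\nu$ is skew-symmetric and commutes with $|J_\nu|$. Hence
\[|\omega|^2=\frac14\,\frac{|J_\nu|^2}{\sin^2(\sigma|J_\nu|)}w\cdot w=1-\partial_\sigma\Phi=1.\]
For $v=0$ the critical point is $(|w|/2,0)$, and $\omega(w,0)=w/|w|$. Thus $\omega$ is a submersion into $S^{n-1}$ at $y_0$. This gives the last assertion, for any small neighborhood $\Omega$ of $y_0$.

Finally, for $x=(z,u)\in B_{\varepsilon_0\sqrt t}$, Taylor's formula gives
\[t\phi(y\,\delta_{1/t}x)=t\phi(y)+\omega(y)\cdot z+O\big((|z|^2+|u|)/t\big),\]
and the error is $O(\varepsilon_0^2)$. Applying \eqref{eq:asymptotics} at the point $y\,\delta_{1/t}x$, with $\Omega$ and $\varepsilon_0$ small, we obtain \eqref{eq:planewave}.
\end{proof}

To relate $T_t$ to the Bochner--Riesz means, let $\ZZ$ be the set of the functions $Z$ on $\left[0,\infty\right[$ which are supported in $[1/2,2]$ and have the form
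\begin{equation}\label{eq:subordination}
Z(\lambda)=\int_{]0,2]}(1-\lambda/R)_+^\alpha\,d\pi(R)
\end{equation}
for a complex measure $\pi$ of total variation at most $1$. If $f$ satisfies \eqref{eq:tame}, then
\begin{equation}\label{eq:domination}
|Z(L/\rho^2)f|\le\sup_{R>0}|S_R^\alpha f|\qquad\text{for all }Z\in\ZZ,\ \rho>0.
\end{equation}
We also put $Z_0(\lambda)=\zeta(\lambda)(1-\lambda)_+^\alpha$.

\begin{lem}\label{lem:subordination}
(i) There is $c>0$ such that $cZ_0\in\ZZ$ and $ct^{-\alpha}P_t\in\ZZ$ for all large $t$.

(ii) If $2\le p\le\infty$ and $\alpha\le(d-1)/2-Q/p$, then neither $k_1$ nor $\breve Z_0$ is in $L^{p'}(G)$.
\end{lem}
\begin{proof}
(i) We use the classical formula (cf.\ \cite{GT})
\[P(\lambda)=\frac1{\Gamma(\alpha+1)}\int_\lambda^\infty(R-\lambda)^\alpha P^{[\alpha+1]}(R)\,dR\qquad\text{for }P\in\Sz(\R),\]
where $P^{[\alpha+1]}=(-d/d\lambda)^{\alpha+1}P$ is the Weyl derivative. This derivative vanishes to the right of $\supp P$, and is $O((1+|R|)^{-2})$ uniformly for $P$ in bounded subsets of $\Sz(\R)$.

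On $\left[0,\infty\right[$, the difference $(1-\lambda)_+^\alpha-Z_0(\lambda)$ agrees with a test function supported in $[-1,1]$. This proves the claim about $Z_0$. The functions $\lambda\mapsto P_t(1+\lambda/t)$ form a bounded subset of $\Sz(\R)$. By rescaling, $t^{-\alpha}P_t$ therefore has the form \eqref{eq:subordination}, with a measure $\pi_t$ such that
\begin{equation}\label{eq:concentration}
d|\pi_t|(R)\lesssim t\,(1+t|R-1|)^{-2}\,dR.
\end{equation}

(ii) Since $k_1-\breve Z_0\in\Sz(G)$, it suffices to consider $k_1$. Suppose that $k_1\in L^{p'}(G)$. Then $R\mapsto k_R$ is bounded and continuous from $\left]0,2\right]$ to $L^{p'}(G)$. The total mass of $\pi_t$ is $t^{-\alpha}P_t(0)=0$, so \eqref{eq:concentration} gives
\[t^{-\alpha}\|\Kern_t\|_{p'}\lesssim t^{-\alpha}\|\breve P_t\|_{p'}\le\int\|k_R-k_1\|_{p'}\,d|\pi_t|(R)\to0\qquad\text{as }t\to\infty.\]
On the other hand, \eqref{eq:planewave} with $x=(0,0)$ gives $\|\Kern_t\|_{p'}\gtrsim t^{(d-1)/2-Q/p}\ge t^\alpha$. This is a contradiction.
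\end{proof}

We will use twice the following standard consequence of the Paley--Zygmund inequality and Fubini's theorem. There is an absolute constant $c_0>0$ such that, if finitely many functions $g_i$ satisfy $\sum_i|g_i|^2\ge\lambda^2$ on a set $E$ of finite measure, then
\begin{equation}\label{eq:signs}
\Big|\Big\{x\in E:\Big|\sum\nolimits_i\pm g_i(x)\Big|\ge\lambda/2\Big\}\Big|\ge c_0|E|\qquad\text{for some choice of signs.}
\end{equation}
By a \emph{block of frequency $\rho$} we mean a function $h\in\Sz(G)$ with $h=\one_{[\rho^2/4,4\rho^2]}(L)h$.

\begin{prp}\label{prp:blocks}
Let $2\le p\le\infty$ and $0<\alpha\le\alpha(p)$. For every $N\ge1$ there exist $\theta>0$, functions $Z_k\in\ZZ$, and blocks $h_k$ of frequencies $\rho_k$ ($k\ge1$), such that $\rho_k\to\infty$, $\|h_k\|_\infty\to0$, and
\[\|h_k\|_p\le\theta^{1/p}/N,\qquad\big|\{x\in B_1:|Z_k(L/\rho_k^2)h_k(x)|\ge N\}\big|\ge\theta.\]
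\end{prp}
\begin{proof}
\emph{Case 1: $\alpha\le(d-1)/2-Q/p$.} By Lemma~\ref{lem:subordination}, $Z=cZ_0$ belongs to $\ZZ$, and there are $h\in\Sz(G)$ with $\|Z(L)h\|_\infty=4N$ and $\|h\|_p$ arbitrarily small. Replacing $h$ by $\tilde\zeta(L)h$, we may assume that $h$ is a block of frequency $1$ and that $\|h\|_\infty$ is arbitrarily small too.

The function $g=Z(L)h$ satisfies $g=\tilde\zeta(L)g$, hence $\|X_jg\|_\infty\lesssim\|g\|_\infty$. After a left translation we thus have $|g|\ge2N$ on $B_{r_0}$, where $r_0>0$ does not depend on $h$. Cover $B_k$ by finitely many left translates of $B_{r_0}$, and let $f$ be the sum of the corresponding translates of $h$, with signs given by \eqref{eq:signs}. Then $|Z(L)f|\ge N$ on a subset of $B_k$ of measure at least $c_0|B_k|$. We take $\rho_k=k$, $Z_k=Z$, $h_k=f\circ\delta_k$ and $\theta=c_0|B_1|$. The number of translates depends only on $k$, so the norms of $h_k$ can be made as small as required.

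\emph{Case 2: $\alpha>(d-1)/2-Q/p$.} Then
\begin{equation}\label{eq:case2}
0<\alpha\le(Q-1)/4-Q/(2p).
\end{equation}
This forces $p>2$; moreover $p<\infty$, because $(Q-1)/4<(d-1)/2$.

We first make a Besicovitch construction in the first layer. Choose orthonormal coordinates in $\R^n$ and a cube $S\subseteq\R^{n-1}$, centered at $0$, such that the directions of the vectors $(1,\tau)$, $\tau\in S$, lie in the cap $C_0$. For a small fixed $c_1>0$, let
\[\Gamma=\{s(1,\tau):0\le s\le c_1,\ \tau\in S\}.\]
Cut $S$ into finitely many congruent slabs $S_i$ according to the value of $\tau_1$, and let $\Gamma_i$ be the corresponding parts of $\Gamma$. Their projections on the plane of the first two coordinates form a subdivision of a triangle. By the Perron tree construction \cite[\S7.2]{Falconer}, we can choose the number of slabs, and vectors $z_i$ with $|z_i|\lesssim c_1$, so that the support of
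\[\Psi=\sum\nolimits_i\one_{z_i+\Gamma_i}\]
has arbitrarily small measure. Since $\int\Psi=|\Gamma|$ and $p/2>1$, the weak $L^{p/2}$ norm of $\Psi$ is then arbitrarily large. In other words, we can choose $\Psi$ and $\lambda>0$ so that
\begin{equation}\label{eq:kakeya}
\lambda^{1/2}\,|\{\Psi\ge\lambda\}|^{1/p}\quad\text{is as large as we wish.}
\end{equation}
We take $c_1$ so small that $\supp\Psi\times\{|u|\le c_1\}\subseteq B_1$. In what follows, constants do not depend on $N$, $\Psi$ or $\lambda$, while $t$ is large depending on them.

Let $\rho=\varepsilon_0\sqrt t$. Partition each $S_i$ into boxes $q$ with sides between $c_2\rho^{-1/2}/2$ and $c_2\rho^{-1/2}$, where $c_2>0$ is small. Let $C_q\subseteq C_0$ be the set of directions corresponding to $q$, and let $\Omega_q=\omega^{-1}(C_q)$. The sets $\Omega_q$ are disjoint, and $|\Omega_q|\gtrsim\rho^{-(n-1)/2}$. For $q\subseteq S_i$, define $f_q$ by
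\[f_q\big((\delta_ty)^{-1}\big)=\one_{\Omega_q}(y)\,e^{-i(t\phi(y)+\rho\,\omega(y)\cdot z_i)}.\]
By \eqref{eq:planewave}, for $x=(z,u)\in B_\rho$,
\[T_tf_q(x)=t^{(d-1)/2}\int_{\Omega_q}e^{i\omega(y)\cdot(z-\rho z_i)}\big(1+e(x,y)\big)\,dy,\qquad|e(x,y)|\le\tfrac14.\]

Suppose that $z/\rho\in z_i+\Gamma_i$. Then $z-\rho z_i=s\omega_*$, where $0\le s\lesssim\rho$ and $\omega_*\in C_q$ for some $q\subseteq S_i$. For $y\in\Omega_q$, if $c_2$ is small enough,
\[|\omega(y)\cdot(z-\rho z_i)-s|=\tfrac s2|\omega(y)-\omega_*|^2\le\tfrac14.\]
Consequently $|T_tf_q(x)|\ge\frac12t^{(d-1)/2}|\Omega_q|\gtrsim t^{(Q-1)/4}$. Summing over $i$, we get
\[\sum\nolimits_q|T_tf_q(z,u)|^2\gtrsim t^{(Q-1)/2}\,\Psi(z/\rho)\qquad\text{on }B_\rho.\]

Let $E=\{\Psi\ge\lambda\}\times\{|u|\le c_1\}$ and $\theta=c_0|E|$. Let $f=\sum_q\pm f_q$, with the signs given by \eqref{eq:signs} for the functions $T_tf_q$ on $\delta_\rho E$. The $f_q$ have disjoint supports, so $\|f\|_\infty\le1$ and $\|f\|_p\lesssim t^{Q/p}$. For a large constant $C$, set
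\[Z=ct^{-\alpha}P_t\in\ZZ,\qquad h=CN\lambda^{-1/2}\,t^{-Q/(2p)}\,\big(\tilde\zeta(L)\beta_0(tU)f\big)\circ\delta_\rho.\]
Then $h$ is a block of frequency $\rho$. By \eqref{eq:case2},
\[|Z(L/\rho^2)h|\ge N\,t^{(Q-1)/4-Q/(2p)-\alpha}\ge N\]
on a subset of $E$ of measure at least $\theta$. Moreover
\[\|h\|_p\lesssim N\lambda^{-1/2},\qquad\|h\|_\infty\lesssim N\lambda^{-1/2}t^{-Q/(2p)}.\]
By \eqref{eq:kakeya}, we can fix $\Psi$ and $\lambda$ so that $\|h\|_p\le\theta^{1/p}/N$ for all large $t$. It remains to let $t$ run through a sequence tending to infinity.
\end{proof}

\begin{theo}\label{thm:divergence}
Let $G$ be a M\'etivier group, $2\le p\le\infty$ and $0<\alpha\le\alpha(p)$. Then there is a function $f\in L^p(G)$, which is continuous, vanishes at infinity and satisfies \eqref{eq:tame}, such that
\[\limsup_{R\to\infty}|S_R^\alpha f(x)|=\infty\qquad\text{for almost every }x\in G.\]
\end{theo}
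\begin{proof}
For $l=1,2,\dots$, apply Proposition~\ref{prp:blocks} with $N=2^l$. This gives a number $\theta_l\le|B_1|$ and a sequence of blocks, of which we select $\lceil1/\theta_l\rceil$. We list all the selected blocks in order as $h_1,h_2,\dots$, with associated data $\rho_j$, $Z_j$, $N_j$, and we set
\[E_j=\{x\in B_1:|Z_j(L/\rho_j^2)h_j(x)|\ge N_j\}.\]
Then $N_j\to\infty$ and $\sum_j|E_j|=\infty$. If $p<\infty$, we also have $\sum_j\|h_j\|_p^p<\infty$. We make the selection inductively, together with numbers $\epsilon_j>0$, in such a way that
\[\rho_{j+1}\ge4\rho_j,\qquad\|h_j\|_\infty\le\epsilon_j,\qquad\epsilon_{j+1}\le\epsilon_j/2,\qquad\big\|h_j\one_{\{|h_j|\le2\epsilon_{j+1}\}}\big\|_p\le2^{-j}.\]

Let $x_j$ be independent random points of $G$, with a common continuous and positive density. For fixed $x$, the probability that $x\in x_jE_j$ is at least $c_x|E_j|$, with $c_x>0$. By the Borel--Cantelli lemma and Fubini's theorem, we can fix the $x_j$ so that almost every $x$ belongs to infinitely many of the sets $x_jE_j$. Set $f_j(x)=h_j(x_j^{-1}x)$ and $f=\sum_jf_j$. The series converges uniformly, so $f$ is continuous and vanishes at infinity.

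To see that $f\in L^p(G)$ when $p<\infty$, let $f_j'=f_j\one_{\{|f_j|>2\epsilon_{j+1}\}}$. Then $\sum_j\|f_j-f_j'\|_p\le1$. If $i$ is the first index with $f_i'(x)\ne0$, then
\[\sum\nolimits_j|f_j'(x)|\le|f_i'(x)|+2\epsilon_{i+1}\le2|f_i'(x)|.\]
Hence $\big\|\sum_j|f_j'|\big\|_p^p\le2^p\sum_j\|h_j\|_p^p<\infty$.

Each $f_j$ is a block of frequency $\rho_j$. Therefore $f$ satisfies \eqref{eq:tame}, and $Z_j(L/\rho_j^2)f=Z_j(L/\rho_j^2)f_j$. By \eqref{eq:domination}, $\sup_R|S_R^\alpha f|\ge N_j$ on $x_jE_j$, so this supremum is infinite almost everywhere. By \eqref{eq:tame} and \eqref{eq:folland}, the means are bounded as long as $R$ is bounded, and the theorem follows.
\end{proof}

\section{Examples and extensions}\label{section:examples}

\subsection{The three ranges}
As a function of $1/p$, the index $\alpha(p)$ has two corners. They are at $p=2Q/(Q-1)$, where its value is $0$, and at $p=2Q/(n-1)$, where its value is $m/2$. On the three-dimensional Heisenberg group,
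\[\alpha(p)=\begin{cases}0&\text{for }2\le p\le8/3,\\3/4-2/p&\text{for }8/3\le p\le8,\\1-4/p&\text{for }8\le p\le\infty,\end{cases}\]
whereas \eqref{eq:GM} reads $\alpha>1-8/(3p)$. In general, the right-hand side of \eqref{eq:GM} is the chord of the graph of $\alpha(p)$ between $p=2Q/(Q-1)$ and $p=\infty$.

\subsection{Global maximal estimates}\label{subsection:global}
Define $f$ by $f((\delta_ty)^{-1})=\one_\Omega(y)e^{-it\phi(y)}$. Then $\|f\|_p\lesssim t^{Q/p}$, while \eqref{eq:planewave} gives $|T_tf|\gtrsim t^{(d-1)/2}$ on a set $\{|z|\le1/4,\ |u|\le ct\}$. By Lemma~\ref{lem:subordination}(i), the maximal operator $\sup_R|S_R^\alpha|$ can thus be bounded on $L^p(G)$ only under the usual condition $\alpha\ge d(1/2-1/p)-1/2$. For $p\ge2Q/(n-1)$, this number exceeds $\alpha(p)$ by $m/p$. Hence, for large finite $p$, Theorem~\ref{thm:convergence} covers a whole interval of orders for which the maximal operator is unbounded on $L^p(G)$.

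\subsection{Other stratified groups}\label{subsection:stratified}
Lemma~\ref{lem:kato} uses only homogeneity, so part of the argument applies in general.

\begin{prp}
Let $L$ be a homogeneous sublaplacian on a stratified group $G$ of step $s$ and homogeneous dimension $Q$. If $2\le p\le\infty$ and
\[\alpha>\max\left\{\Big(1-\frac1s\Big)Qa,\ Qa-\frac12\right\},\]
then the conclusions of Theorem~\ref{thm:convergence} hold.
\end{prp}
\begin{proof}
We repeat \S\S\ref{section:local}--\ref{section:convergence} without the cut-offs $\chi_M(U)$. If $A$ is the generator of the unitary dilations, then $A-Q/2$ is a combination of left-invariant vector fields, whose coefficients are homogeneous polynomials of degree at most $s$. In the proof of Proposition~\ref{prp:trace} we therefore have $\|h_1\|_2\lesssim1$ and $\|Ah_1\|_2\lesssim\rho^s$, and $\kappa(\rho,M)$ is replaced by $\min\{1,\rho^s/t\}^{1/2}$. By \eqref{eq:rough}, the set $E_M$ can be replaced by $B_{t^{1+\varepsilon}}$. The quantity in \eqref{eq:Xi} becomes
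\[(t/\rho)^{Qa}\min\{1,\rho^s/t\}^{1/2}.\]
On $1\le\rho\le t$ it is largest at $\rho=1$ or at $\rho=t^{1/s}$, where it equals $t^{Qa-1/2}$ and $t^{(1-1/s)Qa}$ respectively. The proof of Theorem~\ref{thm:convergence} then applies unchanged.
\end{proof}

For $s=1$ this is the theorem of \cite{CRV}. For every non-abelian stratified group and $2<p<\infty$, the condition is weaker than the condition $\alpha>(Q-1)a$ obtained from \cite{MaMe}, since $Q>s$. As Theorem~\ref{thm:convergence} shows, it is not optimal in general.

\end{document}
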